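\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Haus}{\dim_{\mathrm{H}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Restricted digits in different bases]{Counting numbers with restricted digits in different bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11A63, 11K55, 28A80}
\keywords{digit expansion, Furstenberg's intersection problem, digit-special numbers}

\begin{abstract}
It is conjectured that $82000$ is the largest integer written with the digits $0,1$ alone in bases $3$, $4$ and $5$. Burrell and Yu showed that there are $O_\epsilon(N^\epsilon)$ such integers up to $N$. We improve this to $N^{C\log\log\log N/\log\log N}$, using only the bases $4$ and $5$. The same rate holds for the intersection of any two invariant sets in multiplicatively independent bases whose dimensions sum to less than $1$. We also prove it, unconditionally, for the numbers that miss a digit in every base $b\geq 3$.
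\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A large integer should not have a simple expansion in two unrelated bases at once. Concrete forms of this principle, such as Erd\H{o}s's question on the ternary digits of powers of $2$ \cite{Er}, have proved very hard. The following one is recorded in \cite{OEIS}.

\begin{conj}\label{conj}
A non-negative integer that uses no digits other than $0,1$ in each of the bases $3$, $4$ and $5$ is equal to $0$, $1$ or $82000$.
\end{conj}

Burrell and Yu \cite{BY} proved that the conditions in bases $4$ and $5$ leave only $O_\epsilon(N^\epsilon)$ integers up to $N$. Their proof rests on Furstenberg's intersection conjecture \cite{F70}, settled by Shmerkin \cite{Sh} and Wu \cite{Wu}, in the uniform form given by Yu \cite{Yu}; see also \cite{Au}. Glasscock, Moreira and Richter \cite{GMR} extended the estimate to general multiplicatively invariant sets of integers, and Corso and Shmerkin \cite{CS} extended the intersection theorem to any number of bases. For Conjecture \ref{conj} these works all give $N^{\epsilon}$, with no rate at which $\epsilon$ may tend to $0$. We do not prove the conjecture, but we obtain such a rate. Throughout, put
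\[
\psi(N)=\frac{\log\log\log N}{\log\log N}\qquad (N\geq 100).
\]

\begin{thm}\label{binary}
There is an absolute constant $C$ such that every interval of length $N\geq100$ contains at most $N^{C\psi(N)}$ non-negative integers whose base $4$ and base $5$ expansions use only the digits $0,1$.
\end{thm}

Following \cite{BY}, call a real number $x\geq0$ \emph{digit-special} if, for every $b\geq3$, some digit is missing from its base $b$ expansion. Assuming Schanuel's conjecture, Burrell and Yu showed that there are $O_\epsilon(N^\epsilon)$ digit-special integers up to $N$, and that the digit-special numbers in $[0,1]$ have Hausdorff dimension zero. The theorem of Corso and Shmerkin makes both statements unconditional. Our second result improves both.

\begin{thm}\label{special}
There is an absolute constant $C$ such that, for all $N\geq100$, every interval of length $N$ contains at most $N^{C\psi(N)}$ digit-special integers, and the digit-special numbers in $[0,1]$ can be covered by $N^{C\psi(N)}$ intervals of length $1/N$.
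\end{thm}

Both theorems come from a statement about invariant sets. We call a non-empty closed set $A\subset\R$ \emph{$\times b$ invariant} if $A+1=A$ and $bA\subset A$. Given $\times b_i$ invariant sets $A_1,\dots,A_k$ and $\theta,u\in\R^k$, write
\[
E(\theta,u)=\{x\in[0,1]:\theta_ix+u_i\in A_i\text{ for }1\leq i\leq k\}.
\]
We call $(A_1,\dots,A_d)$ \emph{subcritical} if $b_1,\dots,b_d$ are pairwise multiplicatively independent and $\sum_{i\leq d}\Haus A_i<d-1$. Let $\cN(F,\rho)$ be the least number of closed cubes of side $\rho$ that cover $F$.

\begin{thm}\label{general}
Let $A_i$ be $\times b_i$ invariant for $1\leq i\leq k$, where the $b_i\geq 2$ are integers. Suppose that either
\begin{enumerate}
\item[(I)] $k=2$ and $(A_1,A_2)$ is subcritical, or
\item[(II)] $k=5d+4$, the tuple $(A_1,\dots,A_d)$ is subcritical, and $b_{d+l}=3\cdot2^l$ and $A_{d+l}\neq\R$ for $1\leq l\leq4d+4$.
\end{enumerate}
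Then for each $K\geq1$ there is a constant $C$ such that
\[
\cN(E(\theta,u),1/N)\leq N^{C\psi(N)}
\]
for all $N\geq100$, all $u\in\R^k$ and all $\theta$ with $0<|\theta_i|\leq K$.
\end{thm}

The closest earlier estimate is Yu's \cite[Theorem 1.5]{Yu}. For bases $2,3$ and dimension sum $s<1/2$, it says that the distances in the intersection occupy $O(n^{27s})$ of any $n$ consecutive dyadic scales. This is stronger than (I) when $s<1/27$, but no rate is obtained there in the full range $s<1$. In Theorem \ref{binary} we have $s=0.9306\ldots$.

We examine $E(\theta,u)$ through windows of $L\asymp\log\log N$ consecutive scales. If the covering number grows by more than a fixed power of $L$ across a window, then a magnified piece of the set contains a binary tree of large fixed depth. The main step is to show that such trees occur only for a set of slopes of measure $O(e^{-L})$. This is done by a martingale argument on the tree, with the qualitative intersection theorems as input. Baker's theorem then shows that few windows have an exceptional slope.

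Several ingredients are borrowed. The rotation of slopes under magnification is Furstenberg's idea \cite{F70}, its combination with Baker's theorem appears in \cite{Yu}, and the passage from integers to invariant sets is that of \cite{BY}. The depth of our trees is a variant of the splitting number in \cite{Bat}. The end of the proof of Lemma \ref{align} is an elementary instance of a principle central to Hochman's inverse theorem \cite{Ho}: a sparse set cannot be nearly invariant under a small translation.

\section{Preliminaries}

The letter $C$ denotes positive constants that may change from line to line. They may depend on the bases, the invariant sets and parameters already fixed, but not on the scales, lines or trees under consideration. A set is \emph{$\rho$-separated} if its distinct points are at distance at least $\rho$. A \emph{line} is an affine function $\ell:\R\to\R$.

\subsection{Invariant sets}\label{inv}
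Let $A$ be $\times b$ invariant. Suppose $\theta,\sigma>0$ and $\theta\sigma\leq1$, and let $n\geq0$ be the integer with $\theta'=b^n\theta\sigma\in[1,b)$. If $x=x_0+\sigma x'$ and $u'=b^n(\theta x_0+u)$, then $b^nA\subset A$ gives
\begin{equation}\label{zoom}
\dist(\theta'x'+u',A)\leq\frac{b}{\theta\sigma}\dist(\theta x+u,A).
\end{equation}
The box dimension of $A\cap[0,1]$ equals $\Haus A$ \cite[Proposition III.1]{F67}. By \eqref{zoom} it follows that, for each $\alpha>\Haus A$ and every interval $I$,
\begin{equation}\label{assouad}
\cN(A\cap I,\rho)\leq C(|I|/\rho)^\alpha\qquad(0<\rho\leq|I|\leq1).
\end{equation}

For a non-empty set $\mathcal D\subset\{0,\dots,b-1\}$, consider the sequences $(c_i)_{i\geq1}$ made of a block of zeros, then a block of digits from $\mathcal D$, then zeros. Blocks may be empty or infinite. These sequences form a closed shift-invariant set. Hence the set $A(b,\mathcal D)$ of reals congruent modulo $1$ to one of the sums $\sum c_ib^{-i}$ is $\times b$ invariant. Up to a countable set it is a countable union of similar copies of the Cantor set with digits $\mathcal D$, so
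\[
\Haus A(b,\mathcal D)=\log\#\mathcal D/\log b.
\]
If $x\geq0$ has all its base $b$ digits in $\mathcal D$, apart from leading and trailing zeros, then $xb^{-n}\in A(b,\mathcal D)$ for every $n\in\Z$.

Now let $A_i=A(b_i,\mathcal D_i)$ and take $n$ with $2^n\geq N$. If an integer $x\in[Y,Y+N]$ has its base $b_i$ digits in $\mathcal D_i$ for each $i$, then $(x-Y)/N\in E(\theta,u)$, where $\theta_i=Nb_i^{-n}\in(0,1]$ and $u_i=Yb_i^{-n}$. So the number of such integers is at most
\begin{equation}\label{integers}
2\,\cN(E(\theta,u),1/N).
\end{equation}

\subsection{Intersections of invariant sets}
We use the following case of \cite[Corollary 1.17]{CS}. For $d=2$, which is all that Theorem \ref{binary} needs, it is the uniform Shmerkin--Wu theorem; see \cite[Corollary 1.7]{Yu}.

\begin{thm}\label{CSthm}
Let $(A_1,\dots,A_d)$ be subcritical, $K\geq1$ and $\epsilon>0$. There is a constant $C$ such that
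\[
\cN\Big(\bigcap_{i=1}^d g_i\big(A_i\cap[0,1)\big),\rho\Big)\leq C\rho^{-\epsilon}
\]
for all $0<\rho\leq1$ and all affine maps $g_i$ with slopes in $[1/K,K]$.
\end{thm}

We need a version for approximate intersections.

\begin{lma}\label{tube}
Let $(A_1,\dots,A_d)$ be subcritical, $K\geq1$ and $\epsilon>0$. There is a constant $C$ with the following property. For all lines $\ell_1,\dots,\ell_d$ with slopes in $[1/K,K]$, all intervals $I$ and all $0<\rho\leq|I|\leq1$, the set
\[
F=\{x\in I:\dist(\ell_i(x),A_i)\leq K\rho\text{ for all }i\}
\]
satisfies $\cN(F,\rho)\leq C(|I|/\rho)^\epsilon$.
\end{lma}

\begin{proof}
For $(\theta,u)$ in the compact set $\prod[1,b_i]\times[0,1]^d$, let $E^\eta(\theta,u)$ be the set of $x\in[0,1]$ with $\dist(\theta_ix+u_i,A_i)\leq\eta$ for all $i$. Each $E^0(\theta,u)$ lies in a bounded number of the intersections in Theorem \ref{CSthm}. Applying that theorem with $\epsilon/2$, we find an integer $R\geq2$ such that every $E^0(\theta,u)$ meets at most $R^\epsilon$ of the intervals $[j/R,(j+1)/R]$, $0\leq j<R$.

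The same is true of every $E^\eta(\theta,u)$ for some $\eta>0$. Otherwise take counterexamples with $\eta\to0$, and pass to a subsequence along which $(\theta,u)$ converges and the family of intervals met is constant. The limiting set $E^0(\theta,u)$ then meets all these intervals, a contradiction.

Put $C'=K^2\max_ib_i/\eta$. If $I'$ is a closed interval with $C'\rho\leq|I'|\leq1/K$, then by \eqref{zoom} the rescaling of $I'$ to $[0,1]$ sends $F\cap I'$ into some $E^\eta(\theta,u)$. So $F$ meets at most $R^\epsilon$ of the $R$ equal parts of $I'$. To finish, cut $I$ into $\lceil K\rceil$ equal parts, and subdivide repeatedly until the length is below $C'\rho$.
\end{proof}

\subsection{Equidistribution}
We call a tuple of bases $(a_1,\dots,a_D)$ \emph{Diophantine} if there are $c,\kappa>0$ such that $\alpha=(1/\log a_1,\dots,1/\log a_D)$ satisfies
\[
|h\cdot\alpha|\geq c|h|^{-\kappa}\qquad(h\in\Z^D\setminus\{0\}),
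\]
where $|h|=\max|h_i|$.

\begin{lma}\label{equi}
For a Diophantine tuple, let $0<\rho\leq1$ and $n\geq\rho^{-D-\kappa}$. For every $y\in\R^D$ and every cube $Q$ of side $2\rho$, the set of $t\in[0,n]$ with $y-t\alpha\in Q+\Z^D$ has measure at most $C\rho^Dn$.
\end{lma}

\begin{proof}
Let $H=\max\{1,\lfloor1/(2\rho)\rfloor\}$, so that $1/(4\rho)\leq H\leq1/\rho$. Let $\Phi\geq 0$ be the product of $D$ Fej\'er kernels of order $H$, centred at the centre of $Q$. Then $\Phi\geq(4H/\pi^2)^D$ on $Q$. Its Fourier coefficients have modulus at most $1$ and vanish for $|h|\geq H$. Integrating term by term gives $\int_0^n\Phi(y-t\alpha)\,dt\leq n+CH^{D+\kappa}\leq Cn$.
\end{proof}

\subsection{Trees}
Let $r\geq0$ and $M\geq2$ be integers, and let $(x_\omega)_{\omega\in\{0,1\}^r}$ be distinct reals. The words $\omega$ are the \emph{leaves}, and the binary words of length less than $r$ are the \emph{nodes}. For a word $v$ of length at most $r$, put $x_v=x_{v0\cdots0}$ and $F_v=\{x_\omega:\omega\text{ begins with }v\}$. For a node $v$, put $d_v=|x_{v1}-x_{v0}|$. We call $(x_\omega)$ an \emph{$(r,M)$-tree} if
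\[
\diam F_{v0}\leq d_v/M\quad\text{and}\quad\diam F_{v1}\leq d_v/M\qquad\text{for every node }v.
\]
An $(r,M)$-tree contains an $(r',M')$-tree whenever $r'\leq r$ and $M'\leq M$.

\begin{lma}\label{notree}
Let $L\geq1$ and $r\geq1$. If $E\subset[0,1]$ contains no $e^{-L}$-separated $(r,M)$-tree, then $\cN(E,e^{-L})\leq(CL)^r$, where $C$ depends only on $M$.
\end{lma}

\begin{proof}
Put $P=2(M+1)$ and $T=\lceil2L\rceil$. Let $S\subset[0,1]$ be $e^{-L}$-separated with $\#S\geq2$. We claim that $S$ has two subsets, each with at least $\#S/(2PT)$ points, whose distance is positive and at least $M$ times the diameter of either.

Start with $I_0=[0,1]$. Given $I_i$, cut it into $P$ equal closed pieces, and call a piece rich if it contains at least $\#S/(2PT)$ points of $S$. If two rich pieces have at least $M$ pieces between them, the claim holds. Otherwise all rich pieces lie among $M+1$ consecutive pieces. Their union $I_{i+1}$ has length $|I_i|/2$, and $I_i\setminus I_{i+1}$ contains fewer than $\#S/(2T)$ points of $S$. This cannot happen $T$ times, since $I_T$ would have length less than $e^{-L}$ and contain more than $\#S/2\geq1$ points.

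By the claim and induction on $r$, an $e^{-L}$-separated subset of $[0,1]$ with at least $(2PT)^r$ points contains an $(r,M)$-tree. Apply this to a maximal $e^{-L}$-separated subset of $E$.
\end{proof}

\section{Baker's theorem and a reduction to trees}

We first recall \cite[Theorem 3.1]{Ba} in the case that we need.

\begin{thm}[Baker]\label{baker}
Let $p,q\geq2$ and $D\geq1$ be integers. There is a constant $C$ such that, for all algebraic numbers $\beta_1,\beta_2$ of degree at most $D$ and height at most $H\geq2$, the number $\beta_1\log p+\beta_2\log q$ is either zero or of modulus greater than $H^{-C}$.
\end{thm}

\begin{lma}\label{dioph}
Every multiplicatively independent pair $(p,q)$ is Diophantine. So is the tuple $(3\cdot2^l)_{1\leq l\leq D}$, for every $D\geq1$.
\end{lma}

\begin{proof}
The first statement is Theorem \ref{baker} with integer coefficients. For the second, put $\xi=\log3/\log2$, which is transcendental by the Gelfond--Schneider theorem. For $h\in\Z^D\setminus\{0\}$ we have
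\[
\sum_{l=1}^D\frac{h_l}{\log(3\cdot2^l)}=\frac{P(\xi)}{\log2\,\prod_l(\xi+l)},\qquad P(X)=\sum_lh_l\prod_{l'\neq l}(X+l').
\]
The integer polynomial $P$ is non-zero, because $P(-l)\neq0$ when $h_l\neq0$. It has degree less than $D$ and height at most $C|h|$. So each root $\beta$ of $P$ has degree less than $D$ and height at most $C|h|$. Theorem \ref{baker}, applied to $\log3-\beta\log2\neq0$, gives $|\xi-\beta|\geq(C|h|)^{-C}$. Multiplying over the roots bounds $|P(\xi)|$ from below as required.
\end{proof}

The next lemma reduces Theorem \ref{general} to showing that trees are rare. Given invariant sets $A_1,\dots,A_k$, a set $G\subset\{1,\dots,k\}$ and integers $r,M$, consider those $\theta\in\prod_{i=1}^k[1,b_i]$ for which some $E(\theta,u)$ contains an $e^{-L}$-separated $(r,M)$-tree. Let $\mathcal B_L\subset\R^G$ be the set of their projections $(\theta_i)_{i\in G}$.

\begin{lma}\label{reduce}
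Suppose that $(b_i)_{i\in G}$ is Diophantine. Suppose also that there are $r,M,C_0$ such that, for every $L\geq1$, the set $\mathcal B_L$ is covered by cubes of a common side $\rho\in[e^{-C_0L},1]$ with total volume at most $C_0e^{-L}$. Then the conclusion of Theorem \ref{general} holds for $0<\theta_i\leq1$.
\end{lma}

The general case of Theorem \ref{general} follows from the case $0<\theta_i\leq1$. Indeed, we may replace $A_i$ by $-A_i$ where necessary, cut $[0,1]$ into $\lceil K\rceil$ equal parts, and rescale each part.

\begin{proof}[Proof of Lemma \ref{reduce}]
Write $E=E(\theta,u)$, $D=\#G$, $n=\log N$ and
\[
L=\frac{\log n}{C_0(D+\kappa)}.
\]
We may assume that $N$ is large. For $t\geq0$, put $\theta_i(t)=b_i^{\{(\log\theta_i-t)/\log b_i\}}$, where the braces denote the fractional part. By \eqref{zoom}, for every interval $I$ of length $e^{-t}$, the rescaling of $I$ to $[0,1]$ sends $E\cap I$ into a set $E(\theta(t),u')$. Call $t$ \emph{bad} if $(\theta_i(t))_{i\in G}\in\mathcal B_L$. Lemma \ref{notree} gives
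\[
\cN(E,e^{-t-L})\leq\cN(E,e^{-t})\cdot
\begin{cases}(CL)^r&\text{if $t$ is not bad},\\ 2e^L&\text{if $t$ is bad}.\end{cases}
\]

The map $x\mapsto\log x/\log b_i$ is $2$-Lipschitz on $[1,b_i]$, and $n\geq\rho^{-D-\kappa}$. Applying Lemma \ref{equi} to each cube of the cover, we see that the bad $t\in[0,n]$ have measure at most $Ce^{-L}n$. Hence, for some $t_0\in[0,L)$, at most $Ce^{-L}n/L$ of the points $t_0+jL\in[0,n]$ are bad. Start from $\cN(E,e^{-t_0})\leq2e^L$ and iterate along these points. This gives
\[
\log\cN(E,e^{-n})\leq\Big(\frac nL+1\Big)r\log(CL)+\Big(1+\frac{Ce^{-L}n}{L}\Big)(L+1)\leq C\,\frac{n\log\log n}{\log n}.\qedhere
\]
\end{proof}

\section{Lines through a tree}\label{lines}

This section contains the argument common to both cases of Theorem \ref{general}. Suppose that each leaf of a tree confines a line to a sparse set of vertical positions, at most scales. Average these constraints over the leaves below a node. At a typical node the two children give nearly the same average. A small change of slope shifts one child's average against the other's, so it destroys this agreement.

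Fix an integer $\Lambda\geq16$ and $\beta\in(0,1)$, and put
\begin{equation}\label{parameters}
\sigma_j=\Lambda^{-j},\qquad\eta=\frac1{12\Lambda^2},\qquad M=\frac2\eta,\qquad r=\Big\lceil\frac{144\Lambda}{\beta\eta^3}\Big\rceil.
\end{equation}
Let $(x_\omega)$ be an $(r,M)$-tree and let $0\leq h\leq\min_vd_v/M$. For a line $\ell$, write
\[
\|\ell\|_\omega=\max_{|x-x_\omega|\leq h}|\ell(x)|.
\]
Let $\mathcal A$ be the set of all lines with slope in a given interval. Suppose that, for each leaf $\omega$ and each $1\leq j\leq m$, we have a function $g_{\omega,j}:\mathcal A\to[0,1]$ such that, for all $\ell,\ell'\in\mathcal A$,
\begin{gather}
|g_{\omega,j}(\ell)-g_{\omega,j}(\ell')|\leq\|\ell-\ell'\|_\omega/\sigma_j,\label{lip}\\
\int_0^\Lambda g_{\omega,j}(\ell+t\sigma_j)\,dt<\Lambda/8.\label{sparse}
\end{gather}
Let $f_{v,j}$ be the average of $g_{\omega,j}$ over the leaves that begin with $v$. For a node $v$, we say that $\ell$ is \emph{aligned at $(v,j)$} if $f_{v,j}(\ell)\geq3/4$ and
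\[
|f_{v0,j}(\ell+t\sigma_j)-f_{v1,j}(\ell+t\sigma_j)|\leq\eta\qquad\text{for all }|t|\leq2\Lambda.
\]

\begin{lma}\label{align}
In this setting the following hold.
\begin{enumerate}
\item[(i)] Suppose that $\sum_{j=1}^m g_{\omega,j}(\ell)\geq(1-\beta)m$ for every leaf $\omega$. Then there are a node $v$ and a set $J\subset\{1,\dots,m\}$ with $\#J\geq(1-5\beta)m$ such that $\ell$ is aligned at $(v,j)$ for all $j\in J$.
\item[(ii)] Let $\ell,\ell'$ be aligned at $(v,j)$, with slopes $\theta,\theta'$. If $|\ell(x_v)-\ell'(x_v)|\leq\sigma_{j-1}$ and $d_v|\theta-\theta'|\leq\sigma_j/8$, then $d_v|\theta-\theta'|\leq\sigma_{j+1}$.
\end{enumerate}
\end{lma}

\begin{lma}\label{cover}
Let $\Theta\subset[0,K]$, let $0<\delta\leq K$, and let $J\subset\{1,\dots,m\}$ have $\#J\geq(1-5\beta)m$. Suppose that $\delta|\theta-\theta'|\notin(\sigma_{j+1},\sigma_j/8]$ for all $j\in J$ and $\theta,\theta'\in\Theta$. Then
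\[
\cN(\Theta,\sigma_m/\delta)\leq(K^2\Lambda+1)\,8^m\Lambda^{5\beta m}.
\]
\end{lma}

\subsection{Proof of Lemma \ref{align}}
(i) Choose $j$ uniformly from $\{1,\dots,m\}$. Independently, choose $i$ uniformly from $\{0,\dots,r-1\}$ and then $v$ uniformly from $\{0,1\}^i$. The mean of $1-f_{v,j}(\ell)$ is at most $\beta$. So $f_{v,j}(\ell)<3/4$ with probability at most $4\beta$.

Fix $j$ and $t$, and abbreviate $f_{w,j}(\ell+t\sigma_j)$ to $f_w$. The numbers $S_i=2^{-i}\sum_{|w|=i}f_w^2$ lie in $[0,1]$. Since $f_w=(f_{w0}+f_{w1})/2$, we have
\[
S_{i+1}-S_i=2^{-i}\sum_{|w|=i}\tfrac14(f_{w0}-f_{w1})^2.
\]
Summing over $i$ shows that the mean of $(f_{v0}-f_{v1})^2$ is at most $4/r$. Hence $|f_{v0}-f_{v1}|>\eta/2$ with probability at most $16/(r\eta^2)$.

By \eqref{lip}, the difference $f_{v0}-f_{v1}$ is a $2$-Lipschitz function of $t$. If its modulus exceeds $\eta$ somewhere in $[-2\Lambda,2\Lambda]$, then it exceeds $\eta/2$ at a point of $\frac\eta2\Z\cap[-2\Lambda,2\Lambda]$. There are at most $9\Lambda/\eta$ such points, so this has probability at most $144\Lambda/(r\eta^3)\leq\beta$.

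Thus $\ell$ fails to be aligned at $(v,j)$ with probability at most $5\beta$. Some node $v$ therefore has at most $5\beta m$ failures.

(ii) Put
\[
z=\frac{\ell'(x_{v0})-\ell(x_{v0})}{\sigma_j},\qquad y=\frac{(\theta'-\theta)(x_{v1}-x_{v0})}{\sigma_j}.
\]
Since $x_{v0}=x_v$, we have $|z|\leq\Lambda$, and also $|y|\leq1/8$. Suppose for a contradiction that $|y|>1/\Lambda$. For $i=0,1$, let $\phi_i(t)=f_{vi,j}(\ell+t\sigma_j)$. These functions are $1$-Lipschitz.

If $\omega$ begins with $vi$ and $|x-x_\omega|\leq h$, then $|x-x_{vi}|\leq2d_v/M$. The value of $\ell'-\ell$ at $x_{vi}$ is $(z+iy)\sigma_j$. Therefore
\[
\|\ell'-\ell-(z+iy)\sigma_j\|_\omega\leq2|y|\sigma_j/M\leq\eta\sigma_j/2.
\]
By \eqref{lip}, for all $t$ we get
\[
|f_{v0,j}(\ell'+(t-z)\sigma_j)-\phi_0(t)|\leq\frac\eta2,\qquad|f_{v1,j}(\ell'+(t-z)\sigma_j)-\phi_1(t+y)|\leq\frac\eta2.
\]
For $|t|\leq\Lambda$, the alignment of $\ell'$ now gives $|\phi_0(t)-\phi_1(t+y)|\leq2\eta$. The alignment of $\ell$ gives $|\phi_0(t)-\phi_1(t)|\leq\eta$. Hence
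\[
|\phi_1(t+y)-\phi_1(t)|\leq3\eta\qquad(|t|\leq\Lambda).
\]

As $f_{v,j}(\ell)\geq3/4$, we have $\phi_1(0)\geq1/2$. For every integer $0\leq n\leq\Lambda/|y|$, it follows that
\[
\phi_1(ny)\geq\tfrac12-3\eta\Lambda^2=\tfrac14.
\]
Every point between $0$ and $\Lambda y/|y|$ is within $1/8$ of one of these points $ny$. So $\phi_1\geq1/8$ on an interval of length $\Lambda$. This contradicts \eqref{sparse}, averaged over the leaves that begin with $v1$. \hfill$\square$

\subsection{Proof of Lemma \ref{cover}}
We have $\cN(\delta\Theta,\sigma_1)\leq K^2\Lambda+1$, and always $\cN(\delta\Theta,\sigma_{j+1})\leq\Lambda\,\cN(\delta\Theta,\sigma_j)$. For $j\in J$ the factor $\Lambda$ may be replaced by $8$, because $\delta\Theta$ meets each interval of length $\sigma_j/8$ in a set of diameter at most $\sigma_{j+1}$. Multiply these bounds for $1\leq j\leq m$. \hfill$\square$

\section{Digit-special numbers}

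Forbidding one digit in a large base costs very little dimension. Nevertheless, few dilates of a given deep tree fit into the resulting set. The next lemma says this with an exponent that does not depend on the set. It is close in spirit to Glasner's theorem on dilates of subsets of the circle \cite{Gl} and to the growth of entropy under convolution in \cite{LMP}.

\begin{lma}\label{dilate}
Let $B\neq\R$ be $\times a$ invariant. There are $r,M,C$ with the following property. Let $L\geq1$, let $\rho=e^{-4L}$, and let $(x_\omega)$ be an $e^{-L}$-separated $(r,M)$-tree in $[0,1]$. Then the set
\[
\Theta=\{\theta\in[1,a]:\text{for some $u\in\R$, }\dist(\theta x_\omega+u,B)\leq a\rho\text{ for all }\omega\}
\]
satisfies $\cN(\Theta,\rho)\leq C\rho^{-1/2}$.
\end{lma}

\subsection{Proof of Lemma \ref{dilate}}
Almost every $\times a$ orbit is dense modulo $1$, so the closed set $B$ has measure zero. Choose a power $\Lambda\geq16^8$ of $a$ such that the $(2/\Lambda)$-neighbourhood of $B$ meets $[0,1]$ in a set of measure less than $1/8$. Take $\beta=1/40$ and $h=0$, and define $r,M$ by \eqref{parameters}. Let $m$ be the largest integer with $\sigma_m\geq a\rho$. We may assume $m\geq1$, since otherwise $\rho$ is bounded below.

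For lines with slope in $[1,a]$, define
\[
g_{\omega,j}(\ell)=\min\Big\{1,\ \max\big\{0,\ 2-\Lambda\dist(\Lambda^{j-1}\ell(x_\omega),B)\big\}\Big\}.
\]
Then \eqref{lip} holds. As $t$ runs over $[0,\Lambda]$, the number $\Lambda^{j-1}(\ell(x_\omega)+t\sigma_j)$ runs over an interval of length $1$. So \eqref{sparse} holds by the choice of $\Lambda$.

For each $\theta\in\Theta$, choose a line $\ell_\theta(x)=\theta x+u$ as in the definition of $\Theta$. By invariance,
\[
\dist(\Lambda^{j-1}\ell_\theta(x_\omega),B)\leq\Lambda^{j-1}\sigma_m\leq1/\Lambda\qquad(1\leq j\leq m),
\]
so $g_{\omega,j}(\ell_\theta)=1$ for all $\omega$ and $j$. Lemma \ref{align}(i) assigns to $\theta$ one of at most $2^{r+m}$ pairs $(v,J)$.

Let $\theta,\theta'$ have the same pair, and let $j\in J$. The functions $g_{\omega,j}$ do not change when $\sigma_{j-1}$ is added to a line. We may therefore add an integer multiple of $\sigma_{j-1}$ to $\ell_{\theta'}$, keeping it aligned at $(v,j)$, so that its value at $x_v$ is within $\sigma_{j-1}$ of $\ell_\theta(x_v)$. Lemma \ref{align}(ii) gives $d_v|\theta-\theta'|\notin(\sigma_{j+1},\sigma_j/8]$.

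Apply Lemma \ref{cover} to each pair $(v,J)$, with $\delta=d_v\geq e^{-L}$. We obtain
\[
\cN(\Theta,e^L\sigma_m)\leq C\,16^m\Lambda^{m/8}\leq C\Lambda^{m/4}\leq C\rho^{-1/4}.
\]
Since $\sigma_m<a\Lambda\rho$, an interval of length $e^L\sigma_m$ is covered by $Ce^L=C\rho^{-1/4}$ intervals of length $\rho$. \hfill$\square$

\subsection{Proof of Theorem \ref{general} in case (II)}
Put $D=4d+4$ and $G=\{d+1,\dots,d+D\}$. The tuple $(b_i)_{i\in G}$ is Diophantine by Lemma \ref{dioph}. By passing to subtrees, Lemma \ref{dilate} remains true when $r$ and $M$ are increased. Fix $r,M$ that work for all $A_i$ with $i\in G$. Let $L\geq1$ and $\rho=e^{-4L}$.

We first count trees, using only $A_1,\dots,A_d$. By periodicity we may take $u_i\in[0,1]$. Cut $\prod_{i\leq d}[1,b_i]\times[0,1]^d$ into at most $C\rho^{-2d}$ boxes with sides at most $\rho$, and pick a point $(\theta^*,u^*)$ in each. If $(\theta_i,u_i)_{i\leq d}$ lies in that box, then
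\[
E(\theta,u)\subset\{x\in[0,1]:\dist(\theta_i^*x+u_i^*,A_i)\leq2\rho\text{ for }i\leq d\}.
\]
By Lemma \ref{tube} with $\epsilon=2^{-r}$, the set on the right is covered by $C\rho^{-\epsilon}$ intervals of length $\rho$. A tree has $2^r$ leaves. So the $e^{-L}$-separated $(r,M)$-trees that lie in some $E(\theta,u)$ with $\theta\in\prod[1,b_i]$ fall into at most $C\rho^{-2d-1}$ classes, within each of which corresponding points differ by at most $\rho$.

Choose one tree $(x_\omega)$ from each non-empty class. If $E(\theta,u)$ contains a tree of this class, then $\dist(\theta_ix_\omega+u_i,A_i)\leq b_i\rho$ for all $\omega$ and all $i\in G$. By Lemma \ref{dilate}, the vector $(\theta_i)_{i\in G}$ lies in a union of $C\rho^{-D/2}$ cubes of side $\rho$ that depends only on the class. Hence $\mathcal B_L$ is covered by cubes of side $\rho$ with total volume at most
\[
C\rho^{-2d-1}\rho^{D/2}=C\rho\leq Ce^{-L}.
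\]
Lemma \ref{reduce} completes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{special}}
Let $d=8$ and let $b_1,\dots,b_8$ be $3$, $4$, $5$, $6$, $7$, $10$, $11$, $12$. These bases are pairwise multiplicatively independent, and
\[
\sum_{i=1}^8\frac{\log(b_i-1)}{\log b_i}=6.983\ldots<7.
\]
Let $b_{8+l}=3\cdot2^l$ for $1\leq l\leq36$. Case (II) allows the repetition of $6$ and $12$. There are finitely many ways to choose sets $\mathcal D_i$ of $b_i-1$ digits in these bases. For each choice, the sets $A_i=A(b_i,\mathcal D_i)$ satisfy (II). Every digit-special number has its digits in the $\mathcal D_i$ for one of these choices. The bound for integers now follows from \eqref{integers}. The bound for $[0,1]$ follows by taking $\theta_i=1$ and $u_i=0$. \hfill$\square$

\section{Numbers with binary digits in bases $4$ and $5$}

With only two bases there are too many trees for the preceding count. We instead fix each tree only roughly, and show that a single point of $A_1\times A_2$ on the line nearly determines its slope.

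Let $(A_1,A_2)$ be subcritical with bases $p,q$. Put $K=p+q$ and
\[
Z=(A_1\times A_2)\cap[0,K)^2.
\]
Let $\mathcal A$ be the set of lines with slope in $[1/p,q]$.

\begin{lma}\label{planar}
There are $r,M,C_0$ such that the following holds for all $L\geq1$. Let $\Theta_L$ be the set of slopes of those $\ell\in\mathcal A$ for which $\{x:(x,\ell(x))\in Z\}$ contains an $e^{-L}$-separated $(r,M)$-tree. Then $\Theta_L$ is covered by intervals of a common length $\rho\in[e^{-C_0L},1]$ with total length at most $C_0e^{-L}$.
\end{lma}

\subsection{Proof of Lemma \ref{planar}}
\emph{Step 1: constants.} Fix $s$ with $\Haus A_1+\Haus A_2<s<1$, and put
\[
\gamma=\frac{1-s}2,\qquad\beta=\frac{1-s}{10},\qquad\epsilon=\frac{\beta\gamma}2.
\]
For an integer $\Lambda\geq16$, let $\mathcal Q_j$ be the standard grid of half-open squares of side $\sigma_j=\Lambda^{-j}$. There are $C_1,C_2\geq1$, independent of $\Lambda$, such that the following hold for all $j\geq1$, $Q\in\mathcal Q_{j-1}$ and $\ell\in\mathcal A$.
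\begin{enumerate}
\item[(a)] At most $C_1\Lambda^s$ squares of $\mathcal Q_j$ meet $Z\cap Q$.
\item[(b)] At most $C_2\Lambda^\epsilon$ squares of $\mathcal Q_j$ contain a point $(x,y)\in Z\cap Q$ with $|y-\ell(x)|\leq4\sigma_j$.
\end{enumerate}
Here (a) follows from \eqref{assouad}. For (b), apply Lemma \ref{tube} to the lines $x\mapsto x$ and $\ell$. It covers the relevant values of $x$ by $O(\Lambda^\epsilon)$ intervals of length $\sigma_j$, and each interval accounts for a bounded number of squares.

Now fix $\Lambda$ so large that
\[
K^2C_2\leq\Lambda^\epsilon,\qquad(q+11)C_1\Lambda^{s+\gamma}<\Lambda/8,\qquad16\leq\Lambda^{(1-s)/4},\qquad q+2\leq\Lambda.
\]
Define $r,M$ by \eqref{parameters}. Given $L\geq1$, put
\[
h=\frac{e^{-L}}M,\qquad m=\Big\lceil\frac{4(2^r+2)L}{(1-s)\log\Lambda}\Big\rceil,\qquad\rho=e^L\sigma_m.
\]
Then $e^{-CL}\leq\rho\leq1$.

The $e^{-L}$-separated $(r,M)$-trees in $[0,K)$ fall into at most $Ce^{2^rL}$ classes, within each of which corresponding points differ by at most $h$. Fix a class and a tree $(x_\omega)$ in it, and note that $h\leq\min_vd_v/M$. Let
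\[
Z_\omega=\{(x,y)\in Z:|x-x_\omega|\leq h\}.
\]
Let $\mathcal L$ be the set of $\ell\in\mathcal A$ whose graph meets every $Z_\omega$. Each element of $\Theta_L$ is the slope of a line in $\mathcal L$ for some class.

\medskip
\emph{Step 2: heavy scales.} Fix a leaf $\omega$. For $\ell\in\mathcal A$, let $n_j(\ell)$ be the number of squares of $\mathcal Q_j$ that contain a point $(x,y)\in Z_\omega$ with $|y-\ell(x)|\leq4\sigma_j$. Call $\ell$ \emph{$j$-heavy} if
\[
n_j(\ell)>\Lambda^{-\gamma}n_{j-1}(\ell).
\]
Define
\[
g_{\omega,j}(\ell)=\max\Big\{0,\ 1-\sigma_j^{-1}\inf\{\|\ell-\ell'\|_\omega:\ell'\in\mathcal A\text{ is $j$-heavy}\}\Big\},
\]
with $g_{\omega,j}=0$ if there is no $j$-heavy line. These functions satisfy \eqref{lip}.

Let $\ell\in\mathcal L$, and let $\nu$ be the number of $j\in\{1,\dots,m\}$ for which $\ell$ is not $j$-heavy. We have $n_0(\ell)\leq K^2$ and $n_m(\ell)\geq1$. The parent of a square counted by $n_j(\ell)$ is counted by $n_{j-1}(\ell)$, so (b) gives $n_j(\ell)\leq C_2\Lambda^\epsilon n_{j-1}(\ell)$. Hence
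\[
1\leq K^2(C_2\Lambda^\epsilon)^m\Lambda^{-\gamma\nu}\leq\Lambda^{2\epsilon m-\gamma\nu}.
\]
Thus $\nu\leq\beta m$, and $\sum_jg_{\omega,j}(\ell)\geq(1-\beta)m$.

\medskip
\emph{Step 3: heavy lines are sparse.} We verify \eqref{sparse}. Fix $\omega$, $j$ and $\ell\in\mathcal A$. Let $\mathcal R$ be the set of squares of $\mathcal Q_{j-1}$ that contain a point $(x,y)\in Z_\omega$ with $|y-\ell(x)|\leq2\sigma_{j-1}$. Let $\mathcal R'$ be the set of their children in $\mathcal Q_j$ that meet $Z$. By (a), $\#\mathcal R'\leq C_1\Lambda^s\#\mathcal R$.

Let $T=\{t\in[0,\Lambda]:g_{\omega,j}(\ell+t\sigma_j)>0\}$, which we may assume is non-empty. For $t\in T$ there is a $j$-heavy line $\ell'$ with
\[
\|\ell'-\ell-t\sigma_j\|_\omega<\sigma_j,\qquad\text{and so}\qquad\|\ell'-\ell\|_\omega\leq\sigma_{j-1}+\sigma_j.
\]
Every square of $\mathcal R$ is counted by $n_{j-1}(\ell')$, since $3\sigma_{j-1}+\sigma_j\leq4\sigma_{j-1}$. Every square counted by $n_j(\ell')$ belongs to $\mathcal R'$, since $\sigma_{j-1}+5\sigma_j\leq2\sigma_{j-1}$. As $\ell'$ is $j$-heavy, more than $\Lambda^{-\gamma}\#\mathcal R$ squares of $\mathcal R'$ therefore contain a point with
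\[
|y-\ell(x)-t\sigma_j|\leq5\sigma_j.
\]
In particular $\mathcal R\neq\emptyset$.

On a square of $\mathcal Q_j$, the quantity $y-\ell(x)$ varies by at most $(q+1)\sigma_j$. So a given square contains such a point only for $t$ in an interval of length $q+11$. Integrating over $t\in T$ gives
\[
|T|\,\Lambda^{-\gamma}\#\mathcal R\leq(q+11)\#\mathcal R'\leq(q+11)C_1\Lambda^s\#\mathcal R.
\]
Hence $|T|<\Lambda/8$, which proves \eqref{sparse}.

\medskip
\emph{Step 4: counting slopes.} Lemma \ref{align}(i) assigns a pair $(v,J)$ to each $\ell\in\mathcal L$. The graph of $\ell$ contains a point $(x,\ell(x))\in Z$ with $|x-x_v|\leq h$. Choose one, and let $Q$ be the square of $\mathcal Q_m$ that contains it. By \eqref{assouad}, at most $C\Lambda^{sm}$ squares of $\mathcal Q_m$ meet $Z$. So there are at most $C2^m\Lambda^{sm}$ triples $(v,J,Q)$.

Let $\ell,\ell'$ have the same triple, and let their slopes be $\theta,\theta'$. Suppose that $j\in J$ and $d_v|\theta-\theta'|\leq\sigma_j/8$. Both graphs meet $Q$, so at the point $x$ chosen for $\ell$ we have $|\ell(x)-\ell'(x)|\leq(q+1)\sigma_m$. Consequently
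\[
|\ell(x_v)-\ell'(x_v)|\leq(q+1)\sigma_m+h|\theta-\theta'|\leq(q+2)\sigma_j\leq\sigma_{j-1}.
\]
Lemma \ref{align}(ii) gives $d_v|\theta-\theta'|\leq\sigma_{j+1}$. By Lemma \ref{cover} with $\delta=d_v\geq e^{-L}$, the slopes belonging to one triple are covered by $C8^m\Lambda^{(1-s)m/2}$ intervals of length $\rho$.

Sum over the triples and over the classes of trees. The resulting cover of $\Theta_L$ has total length at most
\[
Ce^{2^rL}\cdot16^m\Lambda^{sm}\Lambda^{(1-s)m/2}\cdot e^L\Lambda^{-m}\leq Ce^{(2^r+1)L}\Lambda^{-(1-s)m/4}\leq Ce^{-L}.
\]
This proves the lemma. \hfill$\square$

\subsection{Proof of Theorem \ref{general} in case (I)}
Take $G=\{1,2\}$, and take $r,M$ from Lemma \ref{planar}. The pair $(p,q)$ is Diophantine by Lemma \ref{dioph}. Let $\theta\in\mathcal B_L$, so that $E(\theta,u)$ contains an $e^{-L}$-separated $(r,M)$-tree for some $u\in[0,1]^2$. The map
\[
x\mapsto(\theta_1x+u_1,\ \theta_2x+u_2)
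\]
sends this tree to points of $Z$ on a line of slope $\theta_2/\theta_1\in[1/p,q]$. Since $\theta_1\geq1$, their first coordinates again form an $e^{-L}$-separated $(r,M)$-tree. Hence $\theta_2/\theta_1\in\Theta_L$.

For an interval of length $\rho$, the pairs in $[1,p]\times[1,q]$ whose ratio $\theta_2/\theta_1$ lies in it are covered by $C/\rho$ squares of side $\rho$. So Lemma \ref{planar} gives a cover of $\mathcal B_L$ by such squares with total area at most $Ce^{-L}$. Lemma \ref{reduce} completes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{binary}}
The sets $A(4,\{0,1\})$ and $A(5,\{0,1\})$ form a subcritical pair, because
\[
\frac{\log2}{\log4}+\frac{\log2}{\log5}<1.
\]
Apply case (I) of Theorem \ref{general} together with \eqref{integers}. \hfill$\square$

\section{Discussion and Open Problems}

\subsection{The size of the exponent}
The sets of integers in Theorems \ref{binary} and \ref{special} are expected to be finite, so our bounds are presumably far from the truth. The denominator of $\psi(N)$ is, however, the limit of this method. The magnifications visit about $\log N$ slopes, and these cannot be equidistributed at a resolution finer than $1/\log N$. This forces $L\ll\log\log N$.

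The following comparison suggests that much stronger uniform bounds need new arithmetic input. Suppose that positive integers $y_1,\dots,y_k\leq N$ can be written with the digits $0,\pm1$ in bases $4$ and $5$, and that in neither base do two of them have a non-zero digit in the same position. Their $2^k$ subset sums lie in a translate of each of the two binary digit sets. So Theorem \ref{general} gives $k\ll\psi(N)\log N$. Stewart's argument \cite{St} shows that a large integer $y$ needs $\gg\log\log y/\log\log\log y$ non-zero digits in the two bases together, and this gives the same order for $k$. Thus Theorem \ref{general} achieves for arbitrary intersections what Stewart's argument achieves for these very structured ones. A bound $\exp((\log N)^{1-c})$, uniform over translates, would have to exclude $\log N/(\log\log N)^3$ such integers with $(\log\log N)^2$ non-zero digits each. We do not know how to do this.

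\subsection{Two questions}
The numerator of $\psi(N)$ comes only from Lemma \ref{notree}. A geometric progression can have about $L$ points that are $e^{-L}$-separated without containing a deep tree.

\begin{ques}
Does Theorem \ref{general} hold with $1/\log\log N$ in place of $\psi(N)$?
\end{ques}

In case (II), the bases $3\cdot2^l$ supply many slopes that provably vary independently, and this is why Schanuel's conjecture is not needed. They are not available for a prescribed list of bases, such as $3,5,7,11$ in the variant of Graham's problem considered in \cite{BY}.

\begin{ques}
Does the conclusion of Theorem \ref{general} hold for every subcritical tuple?
\end{ques}

\end{document}
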